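\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\m}{m}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\id}{id}

\title[Stability of the null energy condition]{Stability of the null energy condition under non-collapsed Lorentzian Gromov--Hausdorff convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it 2020 Mathematics Subject Classification.} Primary 53C50, 53C23, 83C75. Keywords: null energy condition, Lorentzian Gromov--Hausdorff convergence, causal order, collapse.}

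\begin{document}

\begin{abstract}
We prove that the null energy condition is preserved when globally hyperbolic space-times converge, in the measured Lorentzian Gromov--Hausdorff sense, to a smooth space-time of the same dimension equipped with its volume measure. We assume no further curvature bound, no convergence of metric tensors and no control of the topology. In fact it suffices that the causal order and the normalized volume converge, and the dimension cannot increase in such a limit. If the dimension may drop, stability fails completely: every space-time is locally a limit of space-times that have two more dimensions and satisfy the null energy condition. Hence no synthetic null energy condition that agrees with the classical one can be stable under collapse.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The null energy condition asks that $\ric(v,v)\geq 0$ for every null vector $v$. It is the weakest of the standard pointwise energy conditions of general relativity, and it is the curvature hypothesis in Penrose's singularity theorem \cite{Pen} and in Hawking's area theorem \cite{Haw}. With a view to non-smooth space-times, Ketterer \cite{Ket} showed that it is equivalent to convexity of the Renyi entropy along null hypersurfaces.

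For lower Ricci bounds in Riemannian geometry, and for timelike lower Ricci bounds, a main virtue of such a characterization is that it survives measured Gromov--Hausdorff limits. For the null energy condition it is not clear that any formulation can do so. Null hypersurfaces have volume zero and the time separation vanishes along their generators. So the convergence gives no direct control of the areas and affine parameters in which the condition is expressed. In this article we show that, for smooth limits, the null energy condition is nevertheless stable when the dimension is preserved, and that it is locally lost altogether when two dimensions collapse.

We use the following notions of convergence. Let $(M^{n+1},g)$ be a smooth, globally hyperbolic space-time with time separation $\tau$. Let $\Omega\subset M$ be non-empty, open, relatively compact and causally convex, and let $\m$ be a measure on $M$ with smooth positive density. Let $(M_k,g_k)$ be smooth, globally hyperbolic space-times with time separations $\tau_k$, and let $\m_k$ be a constant multiple of $\vol_{g_k}$. Suppose that $\pi_k:M_k\to\overline\Omega$ are Borel maps with
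\begin{equation}\label{meas}
(\pi_k)_\#\m_k\to \m|_\Omega\quad\mbox{weakly, as finite measures on }\overline\Omega .
\end{equation}
We say that $M_k$ converges to $(\Omega,\tau,\m)$ in the {\it measured Lorentzian Gromov--Hausdorff sense} if in addition
\begin{equation}\label{dist}
\sup_{x,y\in M_k}\big|\tau_k(x,y)-\tau(\pi_k(x),\pi_k(y))\big|\to 0 .
\end{equation}
This is Fukaya's definition \cite{Fuk}, with the Lorentzian distortion used in \cite{Nol, Mul, MiSu}.

For $x_k\in M_k$ we write $x_k\to x$ if $\pi_k(x_k)\to x$. We say that $M_k$ converges {\it causally} to $(\Omega,\leq,\m)$ if \eqref{meas} holds and if, whenever $x_k\to x$ and $y_k\to y$ along a subsequence, the following are true.
\begin{itemize}
\item[(C1)] If $x,y\in\Omega$ and $x\ll y$, then $x_k\ll y_k$ for large $k$.
\item[(C2)] If $x_k\leq y_k$ for all $k$ and one of $x,y$ lies in $\Omega$, then $x\leq y$.
\end{itemize}
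Causal convergence is the weaker notion (Lemma \ref{lem:weaker}). It only involves order and volume, the data on which causal set theory is built \cite{BLMS}.

\subsection{Statement of main results}
All space-times have dimension at least three.

\begin{theorem}\label{main1}
Let $(M_k^{n+1},g_k)$ satisfy the null energy condition and converge in the measured Lorentzian Gromov--Hausdorff sense to $(\Omega,\tau,\vol_g)$, where $\dim\Omega=n+1$. Then $g$ satisfies the null energy condition on $\Omega$.
\end{theorem}

This is a special case of the next theorem, in which time separations do not appear.

\begin{theorem}\label{main2}
Let $(M_k^{N+1},g_k)$ satisfy the null energy condition and converge causally to $(\Omega,\leq,\m)$, where $\dim\Omega=n+1$. Then $n\leq N$. If $n=N$, the metric conformal to $g$ whose volume measure is $\m$ satisfies the null energy condition on $\Omega$.
\end{theorem}

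The assumption on the dimension in Theorem \ref{main1} cannot be dropped.

\begin{theorem}\label{main3}
Let $(M^{n+1},g)$ be any globally hyperbolic space-time. Every point of $M$ has a neighborhood $\Omega$ such that $(\Omega,\tau,\vol_g)$ is the measured Lorentzian Gromov--Hausdorff limit of $(n+3)$-dimensional space-times that satisfy the null energy condition.
\end{theorem}

Timelike lower Ricci bounds were characterized by entropy convexity in \cite{McC20, MoSu}. Their stability under several kinds of convergence was proved by Cavalletti and Mondino \cite{CaMo}, by Mondino, Ryborz and S\"amann \cite{MRS} and by Ketterer \cite{Ket26}. These results need a bound that is uniform along the sequence. McCann \cite{McC24} showed that the null energy condition amounts to a timelike lower Ricci bound on each compact set, but it gives no control of the constant (Example \ref{ex:wall}). He also showed that the resulting synthetic condition is unstable, by means of weighted manifolds that converge to a pair of points. That example leaves open what happens when the limit is a space-time, and whether another definition could do better.

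Cavalletti, Manini and Mondino \cite{CMM1, CMM2} introduced a null energy condition for synthetic null hypersurfaces and proved that it is stable. There one assumes that the null hypersurfaces themselves converge, together with their affine parameters and measures. See \cite{CMM3} for a survey and \cite{BGG} for affine parameters in low regularity. In Theorems \ref{main1} and \ref{main2} nothing of this kind is assumed.

We describe the proof. Along each light ray of $M_k$ the null energy condition makes the $N$-th root of the volume of a truncated light cone subadditive. This inequality has a linear form, which we integrate over all light rays. The resulting averages are Dirichlet energies $-\int g_k^{-1}(dh,du)\,d\vol$ of two volume functions in the sense of Geroch \cite{Ger}. Volume functions converge uniformly, but we know nothing about their derivatives. However, the energy is symmetric, so it can also be computed along the light cones that define $h$. There the area element is unimodal, and an integration by parts removes the derivative from $u$, as in the div-curl lemma \cite{Mur}. It remains to exclude that the area concentrates in short instants of time, so that the normalized limit is trivial. For this we prove a null version of the segment inequality of Cheeger and Colding \cite{ChCo} whose constant does not depend on affine lengths.

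The paper is organized in the following way. Section 2 collects facts about light cones and volume functions. In Section 3 we prove the three theorems. In Section 4 we draw consequences for limit space-times and for synthetic null energy conditions.

\section{Preliminaries}

\subsection{Lorentzian manifolds}
We refer to \cite{ON} for causality theory. Space-times are smooth and time-oriented, $g=\langle\cdot,\cdot\rangle$ has signature $(-,+,\dots,+)$, and null geodesics are future directed. They are affinely parametrized unless stated otherwise. We put $I(x,y)=I^+(x)\cap I^-(y)$ and $J(x,y)=J^+(x)\cap J^-(y)$. A set is causally convex if it contains $J(x,y)$ whenever it contains $x$ and $y$.

In this section $(M^{n+1},g)$ is globally hyperbolic. Then $\leq$ is closed, $\tau$ is continuous, the sets $J(x,y)$ are compact, and every point has arbitrarily small causally convex neighborhoods. A {\it null segment} is a compact piece of a null geodesic. It is achronal if and only if its endpoints are not chronologically related.

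A $C^1$ function $f$ is {\it temporal} if $df(v)>0$ for all future directed causal $v\neq0$. For covectors we write
$$[\omega,\xi]=-g^{-1}(\omega,\xi).$$
Call a covector {\it non-negative} if it is non-negative on the future cone. For two such covectors $[\omega,\xi]\geq0$, and the inequality is strict if one is timelike and the other is not zero.

\subsection{Convergence}
By \eqref{meas}, every $x\in\Omega$ is the limit of a sequence $x_k\in M_k$.

\begin{lemma}\label{lem:weaker}
Measured Lorentzian Gromov--Hausdorff convergence implies causal convergence.
\end{lemma}
\begin{proof}
(C1) follows from \eqref{dist} and the continuity of $\tau$. For (C2) assume $x\in\Omega$; the other case is the time dual. Let $z\in\Omega\cap I^-(x)$ and $z_k\to z$. Then $z_k\ll x_k\leq y_k$ for large $k$, so $\tau_k(z_k,y_k)\geq\tau_k(z_k,x_k)$. Hence $\tau(z,y)\geq\tau(z,x)>0$. Letting $z\to x$ gives $x\leq y$.
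\end{proof}

\subsection{Area and volume along light cones}
Let $\gamma$ be a null geodesic. Let $\mathcal J_a$ be the matrix solution of the Jacobi equation on $(\gamma')^\perp/\gamma'$, in a parallel orthonormal frame, with $\mathcal J_a(a)=0$ and $\mathcal J_a'(a)=\id$. We set
$$D_\gamma(a,b)=|\det\mathcal J_a(b)|$$
if $\gamma$ is defined and achronal between $a$ and $b$, and $D_\gamma(a,b)=0$ otherwise. This is the area element of the light cone with vertex $\gamma(a)$. Both orders of $a$ and $b$ are allowed. We also set
$$V_\gamma(a,b)=\Big|\int_a^bD_\gamma(a,t)\,dt\Big|.$$
Short null segments are achronal. So the Taylor expansion of $\mathcal J_a$ gives, for $a,b=O(\delta)$ and $\delta\to0$,
\begin{equation}\label{taylor}
\big(nV_\gamma(a,b)\big)^{\frac1n}=|b-a|-\frac{\ric(\gamma'(0),\gamma'(0))}{6(n+2)}\,|b-a|^3+O(\delta^4).
\end{equation}
The null energy condition will enter only through the following classical lemma; compare \cite{Gra}.

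\begin{lemma}\label{lem:area}
We have $D_\gamma(a,b)=D_\gamma(b,a)$. If the null energy condition holds, then
\begin{equation}\label{mono}
\frac{D_\gamma(a,b)}{(b-a)^{n-1}}\leq\frac{D_\gamma(a',b')}{(b'-a')^{n-1}}\qquad\mbox{for }a\leq a'<b'\leq b,
\end{equation}
and for all $b$ and $\lambda>0$ the sets $\{a>b: D_\gamma(a,b)>\lambda\}$ and $\{a<b: D_\gamma(a,b)>\lambda\}$ are intervals.
\end{lemma}
\begin{proof}
The Wronskian of $\mathcal J_a$ and $\mathcal J_b$ is constant, so $\mathcal J_a(b)=-\mathcal J_b(a)^T$. This gives the symmetry. No interior point of an achronal null segment is conjugate to an endpoint. By the Raychaudhuri equation (see \cite[Section 3.2]{Ket}), the function $D_\gamma(a,\cdot)^{1/(n-1)}$ is therefore concave on each side of $a$ as long as the segment is achronal. It vanishes at $a$ and beyond that range. This proves the last statement, and it proves \eqref{mono} when $a'=a$. By symmetry we may also move the other endpoint.
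\end{proof}

\subsection{Volume functions}
Let $\psi\geq0$ be a bounded Borel function that vanishes outside a compact set. We define
$$F^-_\psi(p)=\int_{J^-(p)}\psi\,d\vol_g,\qquad F^+_\psi(p)=-\int_{J^+(p)}\psi\,d\vol_g .$$
Both functions are non-decreasing along future directed causal curves.

Let $\mathcal N_p\subset T_pM$ be the future null cone and $\gamma_v(t)=\exp_p(tv)$. Write $v=r(e_0+\vartheta)$ with $e_0$ a future directed unit vector and $\vartheta\in\mathbb S^{n-1}\subset e_0^\perp$. The measure $d\mu_p=r^{n-2}dr\,d\vartheta$ on $\mathcal N_p$ does not depend on $e_0$. It gives the value $1$ to each frame $v,e_2,\dots,e_n$ of $T_v\mathcal N_p=v^\perp$ in which $e_2,\dots,e_n$ are orthonormal. For smooth $\psi$ the derivative of $F^\pm_\psi$ was computed by Chru\'sciel, Grant and Minguzzi \cite{CGM}. We need it for Borel functions.

\begin{lemma}\label{lem:grad}
The functions $F^\pm_\psi$ are locally Lipschitz. For almost every $p$ and all $w\in T_pM$,
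\begin{equation}\label{grad}
dF^\pm_\psi(w)=-\int_{\mathcal N_p}\langle v,w\rangle\,\psi(\gamma_v(\pm1))\,D_{\gamma_v}(0,\pm1)\,d\mu_p(v).
\end{equation}
\end{lemma}
\begin{proof}
We treat $F^+_\psi$. Let $\alpha:[0,1]\to M$ be smooth, future directed and timelike. Consider the map $(s,v)\mapsto\gamma_v(1)$ on the set of pairs with $v\in\mathcal N_{\alpha(s)}$ and $\gamma_v|_{[0,1]}$ achronal. Its image lies in $J^+(\alpha(0))\setminus I^+(\alpha(1))$. It contains each $q\in I^+(\alpha(0))\setminus J^+(\alpha(1))$ that is not on $\alpha$, as one sees by taking the largest $s$ with $\alpha(s)\leq q$. These two sets differ by a set of measure zero.

The image point determines $s$, because $\alpha$ is timelike. It also determines $v$ if $\gamma_v$ remains achronal beyond $1$, because the endpoints of a broken null geodesic are chronologically related. The other vectors $v$ meet each ray of $\mathcal N_{\alpha(s)}$ at most once, and so they form a set of measure zero.

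A variation of $s$ gives a Jacobi field $Y$ with $\langle Y,\gamma_v'\rangle\equiv\langle\alpha'(s),v\rangle$, since all geodesics of the variation are null. The frame $v,e_2,\dots,e_n$ is mapped to $\gamma_v'(1)$ and to vectors in $\gamma_v'(1)^\perp$ that span the area $D_{\gamma_v}(0,1)$. So the Jacobian with respect to $ds\,d\mu_{\alpha(s)}$ is $|\langle\alpha'(s),v\rangle|D_{\gamma_v}(0,1)$. Let $\xi(w)$ be the right hand side of \eqref{grad}. The area formula yields
$$F^+_\psi(\alpha(1))-F^+_\psi(\alpha(0))=\int_0^1\xi(\alpha'(s))\,ds .$$
The form $\xi$ is locally bounded, since by global hyperbolicity the null vectors $v$ with $\gamma_v(0)$ and $\gamma_v(1)$ in a given compact set are bounded. The lemma follows by using charts in which all coordinate lines are timelike.
\end{proof}

Fix a smooth spacelike Cauchy hypersurface $\Sigma$ \cite{BeSa} with future unit normal $e_0$. Let $\mathcal G$ be the set of inextendible null geodesics, parametrized so that $\gamma(0)\in\Sigma$ and $\gamma'(0)=e_0+\vartheta$. It carries the measure $dL=d\vol_\Sigma d\vartheta$. We have the following formula of Santal\'o type.

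\begin{lemma}\label{lem:santalo}
For every non-negative Borel $1$-form $\omega$,
\begin{equation}\label{santalo}
\int_M[\omega,dF^\pm_\psi]\,d\vol_g=\int_{\mathcal G}\iint_{\pm(b-a)>0}\omega(\gamma'(a))\,D_\gamma(a,b)\,\psi(\gamma(b))\,da\,db\,dL .
\end{equation}
If $f$ is locally Lipschitz, then $df(\gamma'(a))=(f\circ\gamma)'(a)$ for almost every $(\gamma,a)$.
\end{lemma}
\begin{proof}
The map $(\gamma,a,r)\mapsto v=r\gamma'(a)$ is a diffeomorphism onto the bundle of future null cones. Under this map $d\mu_p\,d\vol_g=r^{n-2}dr\,da\,dL$. Indeed, the two densities agree at $a=0$, and both are invariant under the geodesic flow $(\gamma,a,r)\mapsto(\gamma,a+tr,r)$, the first one by Liouville's theorem. Together with Rademacher's theorem this gives the last statement. Since $D_{\gamma_v}(0,\pm1)=r^{1-n}D_\gamma(a,a\pm r)$, formula \eqref{santalo} follows from \eqref{grad} with $b=a\pm r$.
\end{proof}

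\section{Proof of the main results}

\subsection{The null energy condition implies two inequalities along light rays}
In this subsection $\gamma$ is a null geodesic in a globally hyperbolic space-time of dimension $N+1$ that satisfies the null energy condition, and $D=D_\gamma$.

\begin{lemma}\label{lem:three}
Let $a<b$ and $\theta\in(0,1)$, and let $\kappa\geq0$ be non-increasing on $(a,\infty)$. Then
\begin{multline*}
\int_b^\infty\kappa(t)D(a,t)\,dt\leq(\theta^{1-N}-1)\int_a^b\kappa(t)D(a,t)\,dt\\
+(1-\theta)^{1-N}\int_b^\infty\kappa(t)D(b,t)\,dt .
\end{multline*}
\end{lemma}
\begin{proof}
For every non-increasing $f\geq0$ we have
\begin{multline*}
\int_b^\infty f(t)(t-a)^{N-1}dt\leq(\theta^{1-N}-1)\int_a^bf(t)(t-a)^{N-1}dt\\
+(1-\theta)^{1-N}\int_b^\infty f(t)(t-b)^{N-1}dt .
\end{multline*}
It suffices to check this for $f=1_{(a,c)}$. If $c\leq b$, the left side vanishes. If $c>b$, it is the convexity inequality
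\begin{equation}\label{convex}
(x+y)^N\leq\theta^{1-N}x^N+(1-\theta)^{1-N}y^N
\end{equation}
with $x=b-a$ and $y=c-b$. Now take $f(t)=\kappa(t)D(a,t)/(t-a)^{N-1}$. By \eqref{mono} this function is non-increasing, and $f(t)(t-b)^{N-1}\leq\kappa(t)D(b,t)$ for $t>b$.
\end{proof}

\begin{remark}
Equality holds in \eqref{convex} for $\theta=x/(x+y)$. So the lemma with $\kappa=1_{(a,c)}$ says that
$$V_\gamma(a,c)^{\frac1N}\leq V_\gamma(a,b)^{\frac1N}+V_\gamma(b,c)^{\frac1N}\qquad\mbox{for }a<b<c .$$
By \eqref{taylor} this inequality characterizes the null energy condition.
\end{remark}

The second inequality bounds the maximum of the area by an average, where the average is taken with an arbitrary density $\omega$.

\begin{lemma}\label{lem:segment}
Let $I$ be an interval, let $\omega\geq0$ be a Borel function on $I$ and let $c>0$. For $b\in I$ put
$$S(b)=\frac{4^N}{c}\Big(\int_ID(z,b)\,\omega(z)\,dz+\iint_{\{z,t\in I:\ |z-b|\leq|t-z|\}}\frac{D(z,t)\,\omega(z)}{|t-z|}\,dz\,dt\Big).$$
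Then $D(a,b)\leq S(b)$ for all $a\in I$ with $|\int_b^a\omega|\geq c$, and
$$\int_IS(b)\,db\leq\frac{3\cdot4^N}{c}\iint_{I\times I}D(z,t)\,\omega(z)\,dz\,dt .$$
\end{lemma}
\begin{proof}
The second assertion is Fubini's theorem. For the first we may assume $\ell=a-b>0$. One of the intervals $[b+\frac\ell4,a]$ and $[b,b+\frac\ell4]$ has $\omega$-mass at least $\frac c2$.

In the first case we use that $D(a,b)\leq4^{N-1}D(z,b)$ for $z\in[b+\frac\ell4,a]$, by \eqref{mono}. So the first term of $S(b)$ is at least $D(a,b)$.

In the second case let $z\in[b,b+\frac\ell4]$ and $t\in[b+\frac\ell2,a]$. Then $z-b\leq\frac\ell4\leq t-z\leq\ell$, and \eqref{mono} gives $D(a,b)\leq4^{N-1}D(z,t)$. So the double integral is at least $4^{1-N}D(a,b)\cdot\frac c2\cdot\frac12$.
\end{proof}

\subsection{Localisation}\label{sec:loc}
We begin the proof of Theorem \ref{main2}. We multiply each $g_k$ by a constant and change $g$ conformally, so that $\m_k=\vol_{g_k}$ and $\m=\vol_g$. Assume that the theorem fails. Then there is a point $o\in\Omega$ such that
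\begin{equation}\label{bad}
n>N,\qquad\mbox{or}\qquad n=N\ \mbox{ and }\ \ric(v,v)<0\ \mbox{ for a null vector }v\in T_oM .
\end{equation}
Choose an open, causally convex neighborhood $U$ of $o$ that is relatively compact in $\Omega$ and in a convex normal neighborhood, and such that \eqref{bad} holds at each point of $U$. Null segments in $U$ are achronal. If $p,q\in U$ satisfy $p\leq q$ but not $p\ll q$, we call $(p,q)$ a {\it null pair}. In that case $J(p,q)$ is a point or the unique null segment from $p$ to $q$.

From now on a {\it volume function} is a function $u=F^\pm_\psi$ with $0\leq\psi\in C_c^\infty(U)$. Writing the integral in normal coordinates at $p$ shows that $u$ is smooth on $U$. By continuity \eqref{grad} holds at every $p\in U$. To $u$ we associate the function
$$u_k=F^\pm_{\psi\circ\pi_k}\quad\mbox{on }M_k,$$
and we extend this notation to sums.

Fix $o^-\ll o\ll o^+$ in $U$ and $o_k^\pm\to o^\pm$. Put $W=I(o^-,o^+)$ and $W_k=I(o_k^-,o_k^+)$. Let $0\leq\chi\in C_c^\infty(U)$ be equal to $1$ near $J(o^-,o^+)$, and set
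$$T=F^-_\chi+F^+_\chi .$$
By \eqref{grad}, $T$ is temporal on $W$. For a curve $\gamma$ in $M_k$ we write $\bar\gamma=\pi_k\circ\gamma$. We denote by $\mathcal G_k$ and $L_k$ the objects of Lemma \ref{lem:santalo} for $M_k$.

\begin{lemma}\label{lem:conv}\hspace{0mm}
\begin{enumerate}
\item Let $x_k\to x$ and $y_k\to y$ with $x,y\in\Omega$. Given a compact set $C\subset I(x,y)$ and a neighborhood $C'$ of $J(x,y)$, we have for large $k$
$$\pi_k^{-1}(C)\subset I(x_k,y_k)\subset J(x_k,y_k)\subset\pi_k^{-1}(C').$$
\item Let $u$ be a volume function. The functions $u_k$ are uniformly bounded, they are locally Lipschitz for large $k$, and $u_k(x_k)\to u(x)$ whenever $x_k\to x\in\Omega$.
\item Let $\gamma_k$ be achronal null segments in $M_k$ whose initial and final points converge to distinct points $p,q\in W$. Then $(p,q)$ is a null pair. Let $\sigma$ be the null geodesic in $W$ through $p$ and $q$, parametrized by $T$. Then the distance between $\bar\gamma_k$ and $\sigma\circ T_k\circ\gamma_k$ tends to zero uniformly.
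\end{enumerate}
The same statements hold along subsequences.
\end{lemma}
\begin{proof}
(1) If one of the inclusions fails for infinitely many $k$, we pass to a convergent subsequence of points that violate it. This contradicts (C1) or (C2).

(2) The bound follows from \eqref{meas}. Let $u=F^-_\psi$; the other sign is the time dual. We cover $\supp\psi$ by finitely many sets $C$ as in (1). It follows that $\psi\circ\pi_k$ vanishes outside a compact set for large $k$, so that Lemma \ref{lem:grad} applies. By (C1), the preimage of a compact subset of $I^-(x)\cap\Omega$ eventually lies in $J^-(x_k)$. By (C2), the preimage of a compact set disjoint from $J^-(x)$ is eventually disjoint from $J^-(x_k)$. Since $J^-(x)\setminus I^-(x)$ has volume zero, \eqref{meas} gives $u_k(x_k)\to u(x)$.

(3) By (C1) and (C2), $(p,q)$ is a null pair. If $\gamma_k(t_k)\to z$ along a subsequence, then $z\in J(p,q)$ by (C2). So $z=\sigma(T(z))$, and $T_k(\gamma_k(t_k))\to T(z)$ by (2).
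\end{proof}

In particular, for large $k$ we have $\chi\circ\pi_k=1$ on $W_k$, and $W_k$ contains the preimage of any given compact subset of $W$.

\subsection{An a priori bound for the area}
Let $K\subset W$ be a closed coordinate ball and let $x\in K$. Null vectors span $T_xM$. Hence there is a point $y\neq x$ in the interior of $K$ that is joined to $x$ by a null segment. It may lie in the past or in the future of $x$. Choose a smooth function $0\leq\psi\leq1$ with $\psi(y)>0$ whose support lies in the interior of $K$ and does not contain $x$. By \eqref{grad}, one of the functions $F^\pm_\psi$ is temporal near $x$.

By compactness we obtain finitely many such functions $\psi_1,\dots,\psi_l$, volume functions $h_i\in\{F^-_{\psi_i},F^+_{\psi_i}\}$ and open sets $B_i\Subset B_i'\Subset W$ such that
\begin{itemize}
\item $h_i$ is temporal on $B_i'$, and $\overline{B_i'}\cap\supp\psi_i=\emptyset$;
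\item the sets $B_j$ cover $K$, and hence they cover each $\supp\psi_i$.
\end{itemize}
On $M_k$ we define a non-negative $1$-form and a number by
$$\omega_k=\sum_{j=1}^l1_{\pi_k^{-1}(B_j)}\,dh_{j,k},\qquad E_k=\int_{M_k}[\omega_k,dT_k]\,d\vol_{g_k}.$$
We shall not estimate $E_k$. It only serves as a normalization.

\begin{proposition}\label{prop:apriori}
For large $k$ we have $0<E_k<\infty$, and there is a measurable function $S_k\geq0$ on $\mathcal G_k\times\R$ with the following properties.
\begin{enumerate}
\item If $\bar\gamma(a)\in\overline{B_i'}$ and $\bar\gamma(b)\in\supp\psi_i$ for some $i$, then $D_\gamma(a,b)\leq S_k(\gamma,b)$.
\item $\iint S_k(\gamma,b)\,db\,dL_k\leq C E_k$, where $C$ does not depend on $k$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\bf 1.} $E_k$ is finite because the functions are locally Lipschitz and the sets $\pi_k^{-1}(B_j)\subset W_k$ are relatively compact. Choose $x\ll y$ with $J(x,y)\subset B_1$, and let $x_k\to x$ and $y_k\to y$. For large $k$ we have $x_k\ll y_k$, $I(x_k,y_k)\subset\pi_k^{-1}(B_1)$ and $h_{1,k}(x_k)<h_{1,k}(y_k)$. So $\omega_k\neq0$ on a subset of $W_k$ of positive measure. Since $\chi\circ\pi_k=1$ on the open set $W_k$, formula \eqref{grad} shows that $dT_k$ is timelike almost everywhere on $W_k$. Hence $E_k>0$.
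\smallskip

{\bf 2.} For a null geodesic $\gamma$ in $M_k$ put
$$\omega_\gamma(a)=\sum_j1_{B_j}(\bar\gamma(a))\,(h_{j,k}\circ\gamma)'(a).$$

{\it Claim.} There is $c>0$ such that the following holds for large $k$. If $\gamma$ is achronal between $a$ and $b$, $\bar\gamma(a)\in\overline{B_i'}$ and $\bar\gamma(b)\in\supp\psi_i$, then $|\int_b^a\omega_\gamma|\geq c$.
\smallskip

{\it Proof of the claim.} Otherwise there are, along a subsequence, such segments $\gamma_k$ with a fixed $i$, convergent endpoints and $\int\omega_{\gamma_k}\to0$. The limits of the endpoints are distinct, so Lemma \ref{lem:conv}(3) gives a limit segment $\sigma$. One of its endpoints lies in $\supp\psi_i$ and hence in some $B_j$. Choose $t_1<t_2$, strictly between the values of $T$ at the endpoints, with $\sigma([t_1,t_2])\subset B_j$. For large $k$, the part of $\gamma_k$ on which $t_1\leq T_k\leq t_2$ is mapped into $B_j$. The increment of $h_{j,k}$ along this part tends to $h_j(\sigma(t_2))-h_j(\sigma(t_1))>0$, a contradiction. $\blacktriangle$
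\smallskip

{\bf 3.} Since $W_k$ is causally convex, $I=\gamma^{-1}(W_k)$ is an interval. Let $S_k(\gamma,\cdot)$ be the function of Lemma \ref{lem:segment} for $I$, $\omega_\gamma$ and $c$, extended by zero. Then (1) follows from the claim. We add the two formulas \eqref{santalo} for $\omega_k$ and $\chi\circ\pi_k$ and obtain
$$\int_{\mathcal G_k}\iint_{I\times I}D_\gamma(z,t)\,\omega_\gamma(z)\,dz\,dt\,dL_k\leq E_k .$$
Now (2) follows from Lemma \ref{lem:segment}.
\end{proof}

\subsection{Convergence of averaged light cones}
The number $E_k$ is a sum of $l$ non-negative terms. After passing to a subsequence there is an index $i$ with
\begin{equation}\label{nontrivial}
\int_{\pi_k^{-1}(B_i)}[dh_{i,k},dT_k]\,d\vol_{g_k}\geq \frac{E_k}{l}\qquad\mbox{for all }k .
\end{equation}
We drop this index and write $h,h_k,\psi,B,B'$. Reversing all time orientations if necessary, we assume $h=F^-_\psi$. The base point of a tangent vector $w$ is denoted by $p_w$.

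\begin{proposition}\label{prop:divcurl}
There is a finite measure $Z$ on the set of null vectors $w$ with $p_w\in\overline{B'}$ and $dT(w)=1$, such that $Z(\{p_w\in\overline B\})>0$ and such that along a subsequence
\begin{equation}\label{divcurl}
\frac1{E_k}\int_{M_k}(\varphi\circ\pi_k)\,[du_k,dh_k]\,d\vol_{g_k}\to\int\varphi(p_w)\,du(w)\,dZ(w)
\end{equation}
for all $0\leq\varphi\in C_c^\infty(B')$ and all volume functions $u$.
\end{proposition}
\begin{proof}
{\bf 1.} Push the measure
$$E_k^{-1}\,1_{\{b<a\}}\,(T_k\circ\gamma)'(a)\,D_\gamma(a,b)\,\psi(\bar\gamma(b))\,da\,db\,dL_k$$
forward by $(\gamma,a,b)\mapsto(\bar\gamma(b),\bar\gamma(a))$, and let $\zeta_k$ be the restriction of the result to $\supp\psi\times\overline{B'}$. The function $T_k\circ\gamma$ is monotone and uniformly bounded. So Proposition \ref{prop:apriori} bounds the total mass of $\zeta_k$. By \eqref{santalo} and \eqref{nontrivial} we have $\zeta_k(\supp\psi\times\overline B)\geq1/l$.

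A subsequence converges weakly to a measure $\zeta$ with $\zeta(\supp\psi\times\overline B)\geq1/l$. By Lemma \ref{lem:conv}(3), $\zeta$ is supported on the compact set $\mathcal P$ of null pairs $(q,p)\in\supp\psi\times\overline{B'}$. For such a pair let $w(q,p)$ be the tangent vector at $p$ of the segment from $q$ to $p$, normalized by $dT(w)=1$. We set $Z=w_\#\zeta$.
\smallskip

{\bf 2.} Fix $\varphi$ and $u$. Extend the continuous function $du(w(q,p))$ from $\mathcal P$ to a continuous function $\rho$ on $\overline\Omega\times\overline\Omega$. For a null geodesic $\gamma$ in $M_k$ put
$$e_{\gamma,b}(a)=\varphi(\bar\gamma(a))\Big((u_k\circ\gamma)'(a)-\rho(\bar\gamma(b),\bar\gamma(a))\,(T_k\circ\gamma)'(a)\Big).$$

{\it Claim.} There are $\varepsilon_k\to0$ such that $|\int_Ie_{\gamma,b}|\leq\varepsilon_k$ whenever $\bar\gamma(b)\in\supp\psi$ and $I\subset(b,\infty)$ is an interval on which $D_\gamma(\cdot,b)>0$.
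\smallskip

{\it Proof of the claim.} By exhaustion it suffices to consider compact intervals $I$ whose right endpoint is mapped into $\supp\varphi$ by $\bar\gamma$. Let $(\gamma_k,b_k,I_k)$ be a sequence of such data. We must show that the integrals tend to zero, and we may pass to subsequences. So we can apply Lemma \ref{lem:conv}(3) to the segments $\gamma_k|_{[b_k,\max I_k]}$. Let $\sigma$ be the limit and $t_k=T_k\circ\gamma_k$. Uniformly on $I_k$ we have
\begin{align*}
\varphi(\bar\gamma_k)&=\varphi(\sigma(t_k))+o(1),\qquad u_k\circ\gamma_k=u(\sigma(t_k))+o(1),\\
\varphi(\bar\gamma_k)\,\rho(\bar\gamma_k(b_k),\bar\gamma_k)&=\varphi(\sigma(t_k))\,(u\circ\sigma)'(t_k)+o(1).
\end{align*}
The functions $t_k$ and $u_k\circ\gamma_k$ are Lipschitz, monotone and uniformly bounded. Therefore
$$\int_{I_k}e_{\gamma_k,b_k}=\int_{I_k}\varphi(\sigma(t_k))\,\big(u_k\circ\gamma_k-u\circ\sigma\circ t_k\big)'\,da+o(1).$$
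The function in the bracket tends to zero uniformly, and $\varphi\circ\sigma\circ t_k$ has uniformly bounded variation. An integration by parts proves the claim. $\blacktriangle$
\smallskip

{\bf 3.} Let $\bar\gamma(b)\in\supp\psi$. By Lemma \ref{lem:area}, the set $I_\lambda=\{a>b:D_\gamma(a,b)>\lambda\}$ is an interval. By Proposition \ref{prop:apriori}(1), $e_{\gamma,b}$ vanishes on $I_\lambda$ if $\lambda\geq S_k(\gamma,b)$. Hence
$$\Big|\int_b^\infty D_\gamma(a,b)\,e_{\gamma,b}(a)\,da\Big|=\Big|\int_0^\infty\int_{I_\lambda}e_{\gamma,b}(a)\,da\,d\lambda\Big|\leq\varepsilon_kS_k(\gamma,b).$$
We multiply by $E_k^{-1}\psi(\bar\gamma(b))$ and integrate with respect to $db\,dL_k$. By \eqref{santalo} for $\omega=(\varphi\circ\pi_k)du_k$ and by Proposition \ref{prop:apriori}(2), the left side of \eqref{divcurl} differs from $\int\varphi(p)\rho(q,p)\,d\zeta_k$ by at most $C\varepsilon_k$. The last integral converges to the right side of \eqref{divcurl}.
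\end{proof}

We now exchange the roles of $h$ and $u$. Push the measures
$$E_k^{-1}\,1_{\{\pm(t-a)>0\}}\,(h_k\circ\gamma)'(a)\,D_\gamma(a,t)\,da\,dt\,dL_k$$
forward by $(\gamma,a,t)\mapsto(\bar\gamma(a),\bar\gamma(t))$, and let $\Phi_k^\pm$ be the restrictions to $B'\times U$.

\begin{corollary}\label{cor:cones}
For every $\Xi\in C_c(B'\times U)$ we have $\int\Xi\,d\Phi_k^\pm\to\int\Xi\,d\Phi^\pm$, where
\begin{equation}\label{limit}
\int\Xi\,d\Phi^\pm=-\int\!\!\int_{\mathcal N_{p_w}}\langle v,w\rangle\,\Xi(p_w,\gamma_v(\pm1))\,D_{\gamma_v}(0,\pm1)\,d\mu_{p_w}(v)\,dZ(w).
\end{equation}
\end{corollary}
\begin{proof}
Let $\Xi(p,q)=\varphi(p)\tilde\psi(q)$ with smooth, non-negative factors, and let $u=F^\pm_{\tilde\psi}$. By \eqref{santalo} for $\omega=(\varphi\circ\pi_k)dh_k$ and the symmetry of $[\cdot,\cdot]$, the integral $\int\Xi\,d\Phi_k^\pm$ equals the left side of \eqref{divcurl}. By \eqref{grad} its limit is \eqref{limit}. In particular the non-negative measures $\Phi_k^\pm$ are locally uniformly bounded. The general case follows by approximation with linear combinations of such products.
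\end{proof}

Thus the averaged light cones of $M_k$ converge to a superposition of light cones of $g$. The measure $Z$ is unknown, but it is the same for the future and for the past cones.

\subsection{Limits without collapse satisfy the null energy condition}

\begin{proof}[Proof of Theorem \ref{main2}]
We derive a contradiction from \eqref{bad}.
\smallskip

{\bf 1.} Choose $x_0\in\overline B$ in the support of the projection of $Z$ to $M$, and an open, causally convex neighborhood $O\subset B'$ of $x_0$. Subtracting the same constant from $h$ and all $h_k$, we assume $h(x_0)=0$. Let $\Gamma$ be the manifold of null geodesics $\sigma$, maximal in $O$, with $h(\sigma(0))=0$ and $dh(\sigma'(0))=1$. We write $\sigma[s]$ for the point of $\sigma$ at which $h=s$, if there is one. If $\sigma(a)=\sigma[s]$ and $\sigma(a')=\sigma[s']$, we put $V_\sigma[s,s']=V_\sigma(a,a')$.

The pairs $(\sigma,s)$ parametrize an open set of null directions over $O$. On this set we substitute $v=r\sigma'(a)$ in \eqref{limit}, where $\sigma(a)=\sigma[s]=p_w$. Then $d\mu_{p_w}=r^{n-2}dr\,d\vartheta_{p_w}(\sigma)$ with a smooth positive density $\vartheta_{p_w}$, and $D_{\gamma_v}(0,\pm1)=r^{1-n}D_\sigma(a,a\pm r)$. So the part of $\Phi^\pm$ carried by the geodesics of $\Gamma$ is the measure
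\begin{equation}\label{beta}
\Xi\mapsto\int\!\!\int_{\pm(t-a)>0}\Xi(\sigma(a),\sigma(t))\,D_\sigma(a,t)\,dt\,d\beta(\sigma,s)
\end{equation}
on $O\times O$, where
$$d\beta=-\langle\sigma'(a),w\rangle\,d\vartheta_{p_w}(\sigma)\,dZ(w)$$
is a Radon measure that does not depend on the sign. The factor $-\langle\sigma'(a),w\rangle$ is positive for all but one direction. By the choice of $x_0$, it follows that $(\sigma,0)\in\supp\beta$ whenever $\sigma(0)=x_0$. Note also that $\Phi^\pm$ gives no mass to the diagonal.
\smallskip

{\bf 2.} Choose $\sigma_0\in\Gamma$ with $\sigma_0(0)=x_0$, and with $\ric(\sigma_0'(0),\sigma_0'(0))<0$ if $n=N$. For small $\delta>0$ we have
\begin{equation}\label{strict}
\begin{aligned}
V_{\sigma_0}[0,2\delta]^{\frac1N}&>V_{\sigma_0}[0,\delta]^{\frac1N}+V_{\sigma_0}[\delta,2\delta]^{\frac1N},\\
V_{\sigma_0}[\delta,-\delta]^{\frac1N}&>V_{\sigma_0}[\delta,0]^{\frac1N}+V_{\sigma_0}[0,-\delta]^{\frac1N}.
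\end{aligned}
\end{equation}
Indeed, the short segments have affine length $\delta+O(\delta^2)$. If $n>N$, the leading term of \eqref{taylor} suffices, since $2^{n/N}>2$. If $n=N$, the linear terms in \eqref{taylor} cancel, and the cubic terms leave a positive multiple of $\delta^3$.

Fix such a $\delta$. By \eqref{strict} and the equality case of \eqref{convex}, there are $\theta\in(0,1)$ and $\eta>0$ such that
\begin{equation}\label{gain}
V_\sigma[s,s+2\delta]-\theta^{1-N}V_\sigma[s,s+\delta]\geq(1+\eta)(1-\theta)^{1-N}V_\sigma[s+\delta,s+2\delta]
\end{equation}
for all $(\sigma,s)$ in a neighborhood of $(\sigma_0,0)$. Let $\Theta\geq0$ be continuous with compact support in this neighborhood.
\smallskip

{\bf 3.} We pass to the limit in Lemma \ref{lem:three}. Let $f\in C_c((\delta,2\delta))$ with $0\leq f\leq1$. Define a function on the null pairs in $O\times O$ by
$$\Xi_0(\sigma[s],\sigma[s'])=\Theta(\sigma,s)f(s'-s)\qquad\mbox{for }\sigma\in\Gamma,$$
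and by zero on all other null pairs. It is continuous with compact support, and we extend it to a non-negative function $\Xi_0\in C_c(O\times O)$. Let $\Xi_1,\Xi_2\in C_c(O\times O)$ be non-negative functions such that for $(\sigma,s)\in\supp\Theta$
\begin{equation}\label{major}
\begin{aligned}
\Xi_1(\sigma[s],\sigma[s'])&\geq\Theta(\sigma,s)&&\mbox{if }s\leq s'\leq s+\delta,\\
\Xi_2(\sigma[s+\delta],\sigma[s'])&\geq\Theta(\sigma,s)&&\mbox{if }s+\delta\leq s'\leq s+2\delta .
\end{aligned}
\end{equation}
Fix $\varepsilon>0$. For a null geodesic $\gamma$ in $M_k$ we abbreviate $\Xi_j(\bar\gamma(a),\bar\gamma(t))$ by $\Xi_j(a,t)$.
\smallskip

{\it Claim.} The following holds for large $k$. If $\gamma|_{[a,c]}$ is achronal and $\Xi_0(a,c)>\varepsilon$, then $h_k(\gamma(c))>h_k(\gamma(a))+\delta$. If moreover $h_k(\gamma(b))=h_k(\gamma(a))+\delta$, then
$$\Xi_0(a,c)-\varepsilon\leq\begin{cases}\Xi_1(a,t)&\mbox{for }t\in[a,b],\\ \Xi_2(b,t)&\mbox{for }t\in[b,c].\end{cases}$$

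{\it Proof of the claim.} Take a sequence of counterexamples with $k\to\infty$, and pass to a subsequence along which all points involved converge. By (C1) and (C2), the endpoints converge to a null pair at which $\Xi_0\geq\varepsilon$. This pair has the form $(\sigma[s],\sigma[s'])$ with $\delta<s'-s<2\delta$, and the value of $\Xi_0$ there is at most $\Theta(\sigma,s)$. By Lemma \ref{lem:conv} the first assertion holds eventually, $\gamma(b)$ converges to $\sigma[s+\delta]$, and $\gamma(t)$ converges to a point $\sigma[s'']$. Here $s''\in[s,s+\delta]$ if $t\in[a,b]$, and $s''\in[s+\delta,s']$ if $t\in[b,c]$. Now \eqref{major} gives a contradiction. $\blacktriangle$
\smallskip

Let $k$ be large and $\gamma\in\mathcal G_k$. The function $h_k\circ\gamma$ is non-decreasing and locally Lipschitz. So all but countably many $s$ in its range have a unique preimage $a(s)$, and the substitution $a=a(s)$ turns $(h_k\circ\gamma)'(a)\,da$ into $ds$. We claim that for almost every $s$, with $a=a(s)$ and $b=a(s+\delta)$,
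\begin{multline}\label{onray}
\int_a^\infty(\Xi_0(a,t)-\varepsilon)_+D_\gamma(a,t)\,dt\leq(\theta^{1-N}-1)\int_a^\infty\Xi_1(a,t)D_\gamma(a,t)\,dt\\
+(1-\theta)^{1-N}\int_b^\infty\Xi_2(b,t)D_\gamma(b,t)\,dt .
\end{multline}
If $s+\delta$ is not in the range of $h_k\circ\gamma$, we read the last term as zero; in that case the left side vanishes by the claim. Otherwise the integrand on the left vanishes for $t\leq b$, and we put
$$\kappa(t)=\sup\big\{(\Xi_0(a,c)-\varepsilon)_+:\ c\geq t,\ \gamma|_{[a,c]}\mbox{ is achronal}\big\},$$
with $\sup\emptyset=0$. This function is non-increasing. By the claim, $\kappa\leq\Xi_1(a,\cdot)$ on $(a,b]$ and $\kappa\leq\Xi_2(b,\cdot)$ beyond $b$. So \eqref{onray} follows from Lemma \ref{lem:three}.

We integrate \eqref{onray} with respect to $E_k^{-1}ds\,dL_k$ and obtain
$$\int(\Xi_0-\varepsilon)_+\,d\Phi_k^+\leq(\theta^{1-N}-1)\int\Xi_1\,d\Phi_k^++(1-\theta)^{1-N}\int\Xi_2\,d\Phi_k^+ .$$
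Let $k\to\infty$ using Corollary \ref{cor:cones}, then let $\varepsilon\to0$ and $f\uparrow1_{(\delta,2\delta)}$. Finally let $\Xi_1$ and $\Xi_2$ decrease to the smallest non-negative functions that satisfy \eqref{major}. This is possible because those functions are upper semicontinuous with compact support. Off the diagonal they satisfy \eqref{major} with equality and vanish on all other pairs, since two distinct points determine $\sigma$. By \eqref{beta} we arrive at
\begin{multline}\label{limitineq}
\int\Theta(\sigma,s)\big(V_\sigma[s,s+2\delta]-\theta^{1-N}V_\sigma[s,s+\delta]\big)\,d\beta\\
\leq(1-\theta)^{1-N}\int\Theta(\sigma,s-\delta)\,V_\sigma[s,s+\delta]\,d\beta .
\end{multline}

{\bf 4.} Let $\Theta_0\geq0$ be continuous, with $\Theta_0(\sigma_0,0)>0$ and with sufficiently small compact support. Put
$$\beta_0=\int\Theta_0(\sigma,s)\,d\beta,\qquad\beta_1=\int\Theta_0(\sigma,s-\delta)\,d\beta .$$
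Both numbers are finite, and $\beta_0>0$ by Step 1. We insert $\Theta=\Theta_0/V_\sigma[s+\delta,s+2\delta]$ in \eqref{limitineq} and use \eqref{gain}. This gives
$$(1+\eta)\beta_0\leq\beta_1 .$$

Step 3 used only that $h_k$ is monotone, locally Lipschitz and converges to $h$, together with the form \eqref{beta} of the limit measure. These facts are invariant under time reversal. So we can repeat the argument with $\Phi^-$, with the levels $s+\delta,\,s,\,s-\delta$ in place of $s,\,s+\delta,\,s+2\delta$, and with the second line of \eqref{strict}. The measure $\beta$ is the same. We obtain
$$(1+\eta')\beta_1\leq\beta_0$$
for some $\eta'>0$. The two inequalities contradict each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Combine Lemma \ref{lem:weaker} and Theorem \ref{main2} with $\m=\vol_g$.
\end{proof}

\begin{example}\label{ex:wall}
The hypotheses do not imply a uniform timelike Ricci bound. Let $g_0$ be the Minkowski metric and $g_k=f_k^{-2}g_0$, where $f_k=1+k^{-1}(x_1^2+k^{-4})^{1/2}$. On each bounded diamond these metrics converge to $g_0$ in the sense of \eqref{meas} and \eqref{dist}. For null $v$ we have $\ric_{g_k}(v,v)=(n-1)f_k^{-1}f_k''\,v_1^2\geq0$. On the other hand $\ric_{g_k}(\partial_0,\partial_0)=-k/f_k\to-\infty$ at $x_1=0$.
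\end{example}

\subsection{Every space-time is locally a collapsed limit}
We collapse a two-sphere over $M$. The time separation of the limit is determined by the point of the sphere at which clocks run fastest, whereas the volume is an average over the sphere. This leaves enough freedom to make the null Ricci curvature positive.

\begin{proof}[Proof of Theorem \ref{main3}]
{\bf 1.} Let $o\in M$ and let $q$ be the round metric on $\mathbb S^2$. Choose a smooth, non-constant function $\alpha$ on $\mathbb S^2$ with $\min\alpha=\alpha(y_0)=0$, so small in $C^2$ that
\begin{equation}\label{fibre}
\ric_q-(n+1)e^{\alpha}\nabla^2e^{-\alpha}+\big((n+1)|d\alpha|^2-\Delta\alpha\big)q\geq\tfrac12q .
\end{equation}
Let $\nu$ be the probability measure proportional to $e^{-(n+1)\alpha}\vol_q$, and let $\bar\alpha=\int\alpha\,d\nu>0$. Choose a smooth function $\phi$ near $o$ with $\phi(o)=0$ and $d\phi(o)=0$ such that $\ric_g+2\bar\alpha\nabla^2\phi$ is positive definite at $o$. For $x$ near $o$ and $y\in\mathbb S^2$ define
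\begin{align*}
A(x,y)&=-(1-\phi(x))\,\alpha(y),\\
2B(x,y)&=-(n-1)\phi(x)\alpha(y)-\log\int e^{2\phi(x)\alpha}\,d\nu,
\end{align*}
and for $r>0$ let
$$G_r=e^{2A}g+r^2e^{2B}q .$$

{\bf 2.} Write $g_y=e^{2A(\cdot,y)}g$ and $q_x=e^{2B(x,\cdot)}q$. For $X$ tangent to $M$ and $Y$ tangent to $\mathbb S^2$ we have
\begin{align*}
\ric_{G_r}(X,X)&=P(X,X)-r^{-2}\lambda_1\,g_y(X,X),\\
\ric_{G_r}(Y,Y)&=Q(Y,Y)-r^2\lambda_2\,q_x(Y,Y),\\
\ric_{G_r}(X,Y)&=R(X,Y)=-n\,XYA-XYB+(n+1)(XB)(YA),
\end{align*}
where
\begin{align*}
P&=\ric_{g_y}-2e^{-B}\nabla^2_{g_y}e^B,&\lambda_1&=\Delta_{q_x}A+(n+1)q_x^{-1}(dA,dA),\\
Q&=\ric_{q_x}-(n+1)e^{-A}\nabla^2_{q_x}e^A,&\lambda_2&=\Box_{g_y}B+2g_y^{-1}(dB,dB).
\end{align*}
Indeed, in product coordinates each term of a diagonal block of the Ricci tensor contains either two $x$-derivatives or two $y$-derivatives. Each of the two groups of terms is given by the formulas for warped products \cite[Corollary 7.43]{ON}. The mixed block follows from the Codazzi equations of the two totally umbilic foliations.

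The vector $v=X+r^{-1}Y$ is null if and only if $g_y(X,X)=-q_x(Y,Y)$. In that case
$$\ric_{G_r}(v,v)=P(X,X)+\frac2rR(X,Y)+\frac1{r^2}(Q+\lambda_1q_x)(Y,Y)-\lambda_2\,q_x(Y,Y).$$
On $\{o\}\times\mathbb S^2$ we have $A=-\alpha$ and $B=0$, and the first $x$-derivatives of $A$ and $B$ vanish. So there $R=0$, and $Q+\lambda_1q_x\geq\frac12q_x$ by \eqref{fibre}. Moreover, for $g$-null $X\neq0$,
$$P(X,X)=\big(\ric_g-\nabla^2((n-1)A+2B)\big)(X,X)=(\ric_g+2\bar\alpha\nabla^2\phi)(X,X)>0 .$$
Let $|X|$ be a Riemannian norm on $M$ and $|Y|^2=q_x(Y,Y)$. By compactness there are $c,C>0$ and a small diamond $\Omega=I(o^-,o^+)\ni o$ such that on $\overline\Omega\times\mathbb S^2$ we have $\phi\leq1$, $|\lambda_2|\leq C$ and
\begin{gather*}
P(X,X)\geq c|X|^2-C|g_y(X,X)|,\qquad Q+\lambda_1q_x\geq\tfrac14q_x,\\
|R(X,Y)|\leq\tfrac14\sqrt c\,|X||Y| .
\end{gather*}
For null $v$ it follows that
$$\ric_{G_r}(v,v)\geq c|X|^2-\frac{\sqrt c}{2r}|X||Y|+\Big(\frac1{4r^2}-2C\Big)|Y|^2\geq\Big(\frac3{16r^2}-2C\Big)|Y|^2 .$$
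So $(\Omega\times\mathbb S^2,G_r)$ satisfies the null energy condition for small $r$. It is globally hyperbolic, because its causal cones lie inside those of a product $g+c_rq$ with a constant $c_r>0$.
\smallskip

{\bf 3.} Let $\pi$ be the projection to $\Omega$. We have
$$(n+1)A+2B=-(n+1)\alpha+2\phi\alpha-\log\int e^{2\phi\alpha}\,d\nu .$$
Hence $\int e^{(n+1)A+2B}d\vol_q$ does not depend on $x$, and $\pi_\#\vol_{G_r}$ is a constant multiple of $\vol_g|_\Omega$.

Since $A\leq0$, the time separation $\tau_r$ of $G_r$ satisfies $\tau_r((x,y),(x',y'))\leq\tau(x,x')$. Conversely, let $x\ll x'$ and consider a maximizing unit speed geodesic from $x$ to $x'$. It lies in $\Omega$. A lift of it is causal if its $q$-speed in the sphere is at most $e^{A-B}/r$. So a causal lift can join any two points of the sphere in time $C'r$, where $C'$ does not depend on $r$. If $\tau(x,x')>2C'r$, we move from $y$ to $y_0$, stay at $y_0$, where $A=0$, and finally move to $y'$. Therefore in all cases
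$$\tau(x,x')-2C'r\leq\tau_r((x,y),(x',y'))\leq\tau(x,x').$$
Letting $r\to0$ proves the theorem.
\end{proof}

\section{Applications}

\subsection{Entropy convexity, area monotonicity and incompleteness in the limit}

\begin{corollary}
Let $(M^{n+1},g)$ be globally hyperbolic. Assume that $M$ is covered by sets $\Omega$ for which $(\Omega,\leq,\vol_g)$ is a causal limit of $(n+1)$-dimensional space-times satisfying the null energy condition.
\begin{enumerate}
\item The $(n-1)$-Renyi entropy is convex along the null displacement interpolations of \cite{Ket} in $M$.
\item The area of cross-sections of a future complete null hypersurface in $M$ does not decrease towards the future.
\item If $M$ has a non-compact Cauchy hypersurface and contains a closed future trapped surface, then $M$ is future null incomplete.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem \ref{main2}, $g$ satisfies the null energy condition. Now (1) is \cite[Theorem 1.1]{Ket}, (2) is the area theorem \cite{Haw, Ket}, and (3) is Penrose's theorem \cite{Pen}.
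\end{proof}

A violation of the null energy condition can be detected from approximate values of time separations and volumes, no matter how the geometry behaves at smaller scales.

\begin{corollary}
Assume that $g$ violates the null energy condition at a point of $\Omega$. Then there is $\varepsilon>0$ with the following property. Let $(M',g')$ be a globally hyperbolic space-time of the same dimension, and let $\pi:M'\to\overline\Omega$ be a Borel map that distorts time separations by at most $\varepsilon$. If $\pi_\#\vol_{g'}$ is $\varepsilon$-close to $\vol_g|_\Omega$ in a fixed metric for weak convergence, then $g'$ violates the null energy condition.
\end{corollary}
\begin{proof}
Counterexamples for $\varepsilon=1/k$ would contradict Theorem \ref{main1}.
\end{proof}

This applies, for instance, to a cosmological bounce $-dt^2+a(t)^2|dx|^2$ near a non-degenerate minimum of $a$, where $\ric(v,v)=-(n-1)(\log a)''\,dt(v)^2<0$ for null $v\neq0$.

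\subsection{Synthetic null energy conditions}
Theorem \ref{main1} shows that the null energy condition can consistently be extended by approximation in a fixed dimension. Among the limits of $(n+1)$-dimensional space-times that satisfy it, the smooth, unweighted, $(n+1)$-dimensional ones satisfy it classically. There is no such extension in which the dimension is only an upper bound, as it is for the timelike curvature-dimension condition of \cite{CaMo}.

\begin{corollary}
Consider a property of spaces with a time separation and a measure that is inherited by measured Lorentzian Gromov--Hausdorff limits. Assume that it holds for every globally hyperbolic $(n+3)$-dimensional space-time that satisfies the null energy condition, equipped with any constant multiple of its volume measure. Then it holds for a neighborhood of each point of every globally hyperbolic $(n+1)$-dimensional space-time. In particular, it does not imply the null energy condition for smooth, unweighted space-times.
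\end{corollary}
\begin{proof}
This follows directly from Theorem \ref{main3}.
\end{proof}

\begin{remark}
Our arguments leave some questions open. We do not treat collapse by exactly one dimension. We do not know whether, in equal dimensions, \eqref{dist} and the null energy condition already force the volumes to converge. Finally, the proof of Theorem \ref{main2} uses the smoothness of the limit, and it does not give an intrinsic description of non-smooth limit spaces.
\end{remark}

\begin{thebibliography}{BLMS87}

\bibitem[BS03]{BeSa} A. N. Bernal and M. S\'anchez, \emph{On smooth Cauchy hypersurfaces and Geroch's splitting theorem}, Comm. Math. Phys. \textbf{243} (2003), 461--470.

\bibitem[BLMS87]{BLMS} L. Bombelli, J. Lee, D. Meyer and R. D. Sorkin, \emph{Space-time as a causal set}, Phys. Rev. Lett. \textbf{59} (1987), 521--524.

\bibitem[BGG26]{BGG} S. Burgos, L. Garc\'ia-Heveling and M. Graf, \emph{On the affine parametrization of null geodesics in low regularity}, arXiv:2608.24609.

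\bibitem[CMM24]{CMM1} F. Cavalletti, D. Manini and A. Mondino, \emph{Optimal transport on null hypersurfaces and the null energy condition}, arXiv:2408.08986.

\bibitem[CMM25]{CMM2} F. Cavalletti, D. Manini and A. Mondino, \emph{On the geometry of synthetic null hypersurfaces}, arXiv:2506.04934.

\bibitem[CMM26]{CMM3} F. Cavalletti, D. Manini and A. Mondino, \emph{The null energy condition through the lens of optimal transport: smooth and non-smooth spacetimes}, arXiv:2609.16942.

\bibitem[CM24]{CaMo} F. Cavalletti and A. Mondino, \emph{Optimal transport in Lorentzian synthetic spaces, synthetic timelike Ricci curvature lower bounds and applications}, Camb. J. Math. \textbf{12} (2024), 417--534.

\bibitem[CC96]{ChCo} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. (2) \textbf{144} (1996), 189--237.

\bibitem[CGM16]{CGM} P. T. Chru\'sciel, J. D. E. Grant and E. Minguzzi, \emph{On differentiability of volume time functions}, Ann. Henri Poincar\'e \textbf{17} (2016), 2801--2824.

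\bibitem[Fuk87]{Fuk} K. Fukaya, \emph{Collapsing of Riemannian manifolds and eigenvalues of Laplace operator}, Invent. Math. \textbf{87} (1987), 517--547.

\bibitem[Ger70]{Ger} R. Geroch, \emph{Domain of dependence}, J. Math. Phys. \textbf{11} (1970), 437--449.

\bibitem[Gra11]{Gra} J. D. E. Grant, \emph{Areas and volumes for null cones}, Ann. Henri Poincar\'e \textbf{12} (2011), 965--985.

\bibitem[Haw71]{Haw} S. W. Hawking, \emph{Gravitational radiation from colliding black holes}, Phys. Rev. Lett. \textbf{26} (1971), 1344--1346.

\bibitem[Ket24]{Ket} C. Ketterer, \emph{Characterization of the null energy condition via displacement convexity of entropy}, J. Lond. Math. Soc. (2) \textbf{109} (2024).

\bibitem[Ket26]{Ket26} C. Ketterer, \emph{Convergence of Lorentzian spaces and curvature bounds for generalized cones}, arXiv:2605.11271.

\bibitem[McC20]{McC20} R. J. McCann, \emph{Displacement convexity of Boltzmann's entropy characterizes the strong energy condition from general relativity}, Camb. J. Math. \textbf{8} (2020), 609--681.

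\bibitem[McC24]{McC24} R. J. McCann, \emph{A synthetic null energy condition}, Comm. Math. Phys. \textbf{405} (2024), arXiv:2304.14341.

\bibitem[MiS24]{MiSu} E. Minguzzi and S. Suhr, \emph{Lorentzian metric spaces and their Gromov--Hausdorff convergence}, Lett. Math. Phys. \textbf{114} (2024).

\bibitem[MRS26]{MRS} A. Mondino, V. Ryborz and C. S\"amann, \emph{Stability of synthetic timelike Ricci bounds under $C^0$-limits and applications to impulsive gravitational waves}, arXiv:2605.03172.

\bibitem[MoS23]{MoSu} A. Mondino and S. Suhr, \emph{An optimal transport formulation of the Einstein equations of general relativity}, J. Eur. Math. Soc. \textbf{25} (2023), 933--994.

\bibitem[M\"ul22]{Mul} O. M\"uller, \emph{Lorentzian Gromov--Hausdorff theory and finiteness results}, Gen. Relativity Gravitation \textbf{54} (2022).

\bibitem[Mur78]{Mur} F. Murat, \emph{Compacit\'e par compensation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{5} (1978), 489--507.

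\bibitem[Nol04]{Nol} J. Noldus, \emph{A Lorentzian Gromov--Hausdorff notion of distance}, Classical Quantum Gravity \textbf{21} (2004), 839--850.

\bibitem[O'N83]{ON} B. O'Neill, \emph{Semi-Riemannian geometry with applications to relativity}, Academic Press, 1983.

\bibitem[Pen65]{Pen} R. Penrose, \emph{Gravitational collapse and space-time singularities}, Phys. Rev. Lett. \textbf{14} (1965), 57--59.

\end{thebibliography}
\end{document}
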